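# The strong monodromy conjecture for Newton nondegenerate singularities and their matroid generalization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the poles of the local motivic, topological and $p$-adic zeta functions of a Newton nondegenerate polynomial are roots of its Bernstein–Sato polynomial. There is no restriction on the dimension, the Newton polyhedron or the singular locus. The theorem holds more generally for polynomials that are nondegenerate with respect to an arbitrary hyperplane arrangement. This class contains all central arrangements and all generic linear combinations of products of linear forms.

## 1. Introduction

Let $f$ be a nonzero polynomial on a complex vector space $V$ of dimension $n$, with $f(0)=0$. Let $\mathcal M=K_0(\mathrm{Var}_{\mathbb C})[\mathbb L^{-1}]$, and let $\mu$ be the motivic measure on $V[[t]]$ of total mass $1$. The local motivic zeta function of Denef and Loeser [DL2] is

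$$Z_f(T)=\sum_{m\ge1}\mu\{x\in tV[[t]]:\operatorname{ord}f(x)=m\}\,T^m .$$

Its equivariant version $Z_f^{\hat\mu}$ counts the arcs with $f(x)=t^m+\cdots$, with the $m$-th roots of unity acting on $t$. It has coefficients in the equivariant Grothendieck ring $\mathcal M^{\hat\mu}$, for which we follow [LPS].

Let $b_f$ be the Bernstein–Sato polynomial of $f$ at $0$, and put $\tilde b_f=b_f/(s+1)$. The *strong monodromy conjecture* of Igusa and Denef–Loeser [DL1, DL2] predicts that these series can be written with denominators $1-\mathbb L^{-\nu}T^N$ for which $b_f(-\nu/N)=0$. The *weak* conjecture asks only that $e^{-2\pi i\nu/N}$ be a monodromy eigenvalue at points near $0$.

Our starting point is the motivic zeta function of a matroid [JKU], which is a sum over initial matroids. Koizumi [K] identified its specialization at $\mathbb L=-1$ with the magnitude of tope graphs, and studied which of its apparent poles survive. The monodromy conjecture is the general prediction behind such cancellations. We use the same ingredients, initial matroids and maximal basis weights, to treat arrangements together with the other classical combinatorial case, Newton nondegenerate polynomials.

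### Previous results

- **Plane curves.** The strong conjecture is due to Loeser [L1].
- **Arrangements.** The weak conjecture is due to Budur–Mustață–Teitler [BMT]. The strong conjecture was proved in 2026 by Davis–Yang [DY] and by Wu [W].
- **Newton nondegenerate polynomials, strong form.** Loeser [L2] proved it under nonresonance hypotheses on the polyhedron.
- **Newton nondegenerate polynomials, weak form.** It is known for $n=3$ [LV, BV, Q, LPS], for the topological zeta function when $n=4$ [ELT], and for simplicial Newton polyhedra and some further classes [LPS]. In general even the weak topological statement for isolated nondegenerate singularities was open; see [LPS] and the introduction of [E].
- **Arbitrary polynomials.** There are results for special poles: those of order $n$ or $n-1$ [NX, E], and the so-called remarkable poles [R].

### The theorem

Let $x_1,\dots,x_r$ be nonzero linear forms spanning $V^*$, and use them to regard $V$ as a subspace of $\mathbb C^r$. Let

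$$F=\sum_{a\in\mathcal A}c_ax^a,\qquad f=F|_V,$$

where $\mathcal A\subset\mathbb N^r\setminus\{0\}$ is finite and nonempty and every $c_a\neq0$. For a weight $v\in\mathbb Q^r$, let $V_v=\lim_{t\to0}t^{-v}V$ be the initial subspace. Its matroid is the initial matroid of [JKU, K]. Let $F_v$ be the sum of the terms of $F$ that minimize $a\cdot v$.

**Definition.** The polynomial $f$ is *nondegenerate* if it has such a presentation in which, for every $v\in\mathbb Z_{>0}^r$, the function $F_v|_{V_v}$ has no critical point in $(\mathbb C^*)^r$.

By Euler's relation, any such critical point lies on $F_v=0$. This gives three families of examples.

1. For $V=\mathbb C^r$, the condition is the usual Newton nondegeneracy with respect to compact faces.
2. Every central arrangement, with any multiplicities, is nondegenerate, because $F$ is a monomial.
3. For any linear forms and any $\mathcal A$, generic coefficients $c_a$ give a nondegenerate $f$. Indeed there are finitely many pairs $(V_v,F_v)$, and Bertini's theorem applies to each.

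**Theorem 1.** *Let $f$ be nondegenerate. There is a finite set $\mathcal P$ of pairs $(\nu,N)$ of positive integers, each satisfying $\tilde b_f(-\nu/N)=0$, with the following properties.*

*(a) The series $(\mathbb L-T)Z_f(T)$ lies in $\mathcal M\big[T,\,(1-\mathbb L^{-\nu}T^N)^{-1}:(\nu,N)\in\mathcal P\big]$. The same holds for $Z^{\hat\mu}_f$ over $\mathcal M^{\hat\mu}$.*

*(b) If $Z_{\rm top}$ is the local topological zeta function, every pole of $(s+1)Z_{\rm top}(s)$ is $-\nu/N$ for some $(\nu,N)\in\mathcal P$.*

*(c) Suppose that $V$ and $F$ are defined over a number field. For almost every prime $\mathfrak p$, with residue field of order $q_{\mathfrak p}$, and every multiplicative character $\chi$ of that field, every pole of*

$$(1-q_{\mathfrak p}^{-1-s})\int_{\mathfrak p^{\oplus n}}\chi(\operatorname{ac}f)\,|f|^s\,|dx|$$

*has real part $-\nu/N$ for some $(\nu,N)\in\mathcal P$.*

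Thus the local strong monodromy conjecture, and with it the weak one, holds for every Newton nondegenerate polynomial. Family 2 recovers the known theorem for arrangements; families 1 and 3 are new. We do not address the further refinement that compares orders of poles with multiplicities of roots.

The next consequence needs no genericity. It extends the case of monomial ideals [HMY].

**Corollary 2.** *Let $\mathfrak a$ be a nonzero ideal generated by nonconstant products of linear forms. Every pole of its local topological zeta function is a root of its Bernstein–Sato polynomial $b_{\mathfrak a}$. If the forms are defined over a number field, the same holds for the real parts of the poles of its local Igusa zeta function at almost every prime.*

### Method

Earlier work classifies the facets of the Newton polyhedron that give fake poles. We avoid any classification. Instead of resolving $f=0$, we construct a smooth orbifold minimal model of $V\times\mathbb C_\tau$ on which $W=f/\tau$ is regular. A component of $\tau=0$ is called *essential* if it contains a critical point of $W$ over the origin. We show that inessential components contribute no pole (§3), and that essential components give roots of $\tilde b_f$ (§§4–5).

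Several ideas have precedents. Deducing the nonvanishing of a twisted volume form from Nakano vanishing goes back to Esnault–Viehweg [EV], and [L2, R] also draw on their work. Quek [Q] used stacky modifications to remove fake poles. The link between $\tilde b_f$ and $e^{f/\tau}$ is that of Saito's microlocal $b$-function [Sa]. Lemma 7 is a Białynicki-Birula decomposition written in coordinates.

## 2. The model

### 2.1 Weights

A *basis* is a set $\beta\subset[r]$ such that $(x_i)_{i\in\beta}$ are coordinates on $V$. For $v\in\mathbb R_{\ge0}^r$ put

$$\nu(v)=\max_\beta\sum_{i\in\beta}v_i,\qquad N(v)=\min_{a\in\mathcal A}a\cdot v .$$

The function $\nu$ is denoted $\mathrm{wt}_M$ in [K]. Suppose that $\beta$ attains $\nu(v)$, and write the equations of $V$ as

$$x_j=\sum_{i\in\beta}\gamma_{ji}x_i\qquad(j\notin\beta).\tag{2.1}$$

If $\gamma_{ji}\ne0$, then $\beta-i+j$ is a basis, so $v_i\ge v_j$. The equations of $V_v$ are obtained by keeping the terms with $v_i=v_j$. In particular $V_v$ is graded by $v$.

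### 2.2 The fan

Choose a rational fan subdividing $\mathbb R^r_{\ge0}$ on whose cones both $\nu$ and $N$ are linear. Let $v_\rho$, for $\rho\in R$, be those of its primitive ray generators on which $N>0$. Put

$$\nu_\rho=\nu(v_\rho),\quad N_\rho=N(v_\rho),\quad \alpha_\rho=\nu_\rho/N_\rho,\quad u_\rho=(v_\rho,N_\rho)\in\mathbb Z^{r+1}.$$

Let $e_1,\dots,e_r$ be the first $r$ unit vectors of $\mathbb Z^{r+1}$, and consider the convex cone

$$\sigma=\{(v,m):v\ge0,\ 0\le m\le N(v)\}.$$

Every $(v,m)\in\sigma$ has an expression

$$(v,m)=\sum_\rho\lambda_\rho u_\rho+\sum_i\lambda_ie_i,\qquad \lambda_\rho,\lambda_i\ge0,\tag{2.2}$$

with $\sum\lambda_\rho\nu_\rho\le\nu(v)$. For $m=0$ this is clear. For $m>0$, expand $v$ in the generators of its cone, multiply the coefficients of the $v_\rho$ by $m/N(v)$, and make up the difference with the $e_i$.

Fix a rational $\delta_*>0$ smaller than every nonzero $(\alpha_\rho-\alpha_{\rho'})^2$. Choose distinct generic rational numbers $\delta_\rho\in(0,\delta_*)$, and then a sufficiently small rational $\varepsilon>0$. Define heights

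$$h_\rho=\nu_\rho-\varepsilon N_\rho(\alpha_\rho^2+\delta_\rho).\tag{2.3}$$

By genericity, each point of $\sigma$ has a unique expression (2.2) minimizing $\sum\lambda_\rho h_\rho$. The supports of these expressions are the cones of a simplicial fan $\Sigma$ with support $\sigma$. This is the regular triangulation with heights $h_\rho$ on $u_\rho$ and $0$ on $e_i$, and it does not depend on the small number $\varepsilon$.

We write cones of $\Sigma$ as $I\cup J$, always with $I\subset R$ and $J\subset[r]$. The face $[r]$ of $\sigma$ is a cone of $\Sigma$.

**Lemma 3.** *If $I\in\Sigma$, then some basis attains $\nu(v_\rho)$ for all $\rho\in I$ simultaneously.*

*Proof.* Let $(v,m)=\sum_{\rho\in I}u_\rho$. This expression is minimizing for all small $\varepsilon$. Comparing it with the expression constructed above and letting $\varepsilon\to0$ gives $\sum_{\rho\in I}\nu_\rho\le\nu(v)$. So a basis attaining $\nu(v)$ attains every $\nu_\rho$ with $\rho\in I$. ∎

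From now on we discard the elements of $R$ that are not rays of $\Sigma$.

### 2.3 The orbifold

Let $\hat X\subset\mathbb C^r\times\mathbb C^R$ be the set of points $(y,z)$ whose vanishing coordinates form a cone of $\Sigma$. Put $d_\rho(a)=a\cdot v_\rho-N_\rho\ge0$, and define regular functions

$$x_i=y_i\prod_\rho z_\rho^{v_{\rho,i}},\qquad \tau=\prod_\rho z_\rho^{N_\rho},\qquad w_a=\frac{x^a}{\tau}=y^a\prod_\rho z_\rho^{d_\rho(a)},\qquad W=\sum_a c_aw_a .$$

The torus $\mathbb T=(\mathbb C^*)^R$ acts on $\hat X$ by scaling the $z_\rho$, and scaling the $y_i$ so that $x$ is fixed. Let $G\subset\mathbb T$ be the subgroup that also fixes $\tau$.

This is Cox's construction [CLS, Ch. 5]. The group $G$ acts with finite stabilizers, and $\hat X/G$ is the toric variety of $\Sigma$. The exponents of $x_i,\tau,w_a$ generate the dual cone of $\sigma$, so $(x,\tau,w)$ is a proper map from $\hat X/G$ to affine space.

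Let $\hat Y\subset\hat X$ be the closure of $\{\tau\ne0,\ x\in V\}$. Let $I\in\Sigma$, and take $\beta$ as in Lemma 3. On the open set where $z_\rho\neq0$ for all $\rho\notin I$, the variety $\hat Y$ is the graph

$$y_j=\sum_{i\in\beta}\gamma_{ji}\,y_i\prod_\rho z_\rho^{\,v_{\rho,i}-v_{\rho,j}}\qquad(j\notin\beta).\tag{2.4}$$

Indeed, the right side is regular there by §2.1. These open sets cover $\hat X$. Hence $\hat Y$ is smooth, with local coordinates $(y_\beta,z)$.

Let $\mathcal Y=[\hat Y/G]$. This is a smooth orbifold of dimension $n+1$. Setting the coordinates outside a maximal cone equal to $1$ gives charts that are smooth varieties modulo finite groups. Sheaves on $\mathcal Y$ are $G$-equivariant sheaves on $\hat Y$, and their cohomology is that of their invariant sections on $\hat Y/G$.

Let $B_\rho=\{z_\rho=0\}\subset\mathcal Y$, which may be empty, and put

$$B=\sum B_\rho,\qquad L=\sum\nu_\rho B_\rho .$$

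Let $\Omega^p$ be the bundle of $p$-forms along the fibres of $z:\hat Y\to\mathbb C^R$, and let $dx$ be a constant volume form on $V$. We record four facts.

- **(Y1)** The divisor $B$ has simple normal crossings, and $\mathcal Y\setminus B=V\times\mathbb C^*_\tau$. There $W=f/\tau$.
- **(Y2)** The $\mathbb Q$-divisor $H=\sum h_\rho B_\rho$ is ample relative to $(x,\tau,w)$. It is the restriction of the toric divisor given by the strictly convex function defining $\Sigma$.
- **(Y3)** The form $dx$ generates $\Omega^n(-L)$. Indeed, along the fibres, $dx$ is a constant multiple of $\prod_\rho z_\rho^{\sum_{i\in\beta}v_{\rho,i}}\,dy_\beta$, and the exponent is $\nu_\rho$ for $\rho\in I$.
- **(Y4)** We have $\Omega^1_{\mathcal Y}(\log B)=\Omega^1\oplus\mathcal O\,d\tau/\tau$, and hence $\omega_{\mathcal Y}=\mathcal O(L-B)$. To see this, use the vector fields of $\mathbb T$ to split the logarithmic forms on $\hat Y$ as $\Omega^1\oplus\bigoplus\mathcal O\,dz_\rho/z_\rho$. Then take the annihilator of $\operatorname{Lie}G$.

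### 2.4 Essential rays

For $I\in\Sigma$, let $z_I$ have coordinates $0$ on $I$ and $1$ elsewhere. At $z=z_I$, the equations (2.4) define a linear space $V_I$. It equals $V_v$ for every positive combination $v$ of the $v_\rho$, $\rho\in I$. The fibre of $\hat Y$ over $z_I$ is

$$U_I=\{y\in V_I:I\cup J(y)\in\Sigma\},\qquad J(y)=\{i:y_i=0\}.$$

On this fibre, $W$ is the polynomial

$$F_I=\sum\{c_ay^a:d_\rho(a)=0\text{ for all }\rho\in I\}.$$

Every point of $B$ is represented by some $y\in U_I$ with $I\ne\varnothing$.

Let $U_I^0\subset U_I$ be the locus where $x=0$. Explicitly, $y\in U_I^0$ if for each $i$ with $y_i\neq0$ there is $\rho\in I$ with $v_{\rho,i}>0$.

**Definition.** A ray $\rho\in R$ is *essential* if, for some $I\in\Sigma$ containing $\rho$, the function $F_I|_{V_I}$ has a critical point in $U^0_I$.

We will prove Theorem 1 with $\mathcal P=\{(\nu_\rho,N_\rho):\rho\text{ essential}\}$.

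*Example.* For $f=x_1^3+x_1x_2^2+x_2^5$ on $\mathbb C^2$ we have $u_1=(3,1,5)$ and $u_2=(1,1,3)$, with candidate poles $-4/5$ and $-2/3$. In the relation $3u_1+2e_2=5u_2+4e_1$, the two sides have heights close to $12$ and $10$. So $u_1$ and $e_2$ do not span a cone of $\Sigma$, and $y_2\neq0$ on $B_1$. There $\partial W/\partial y_1=y_2^2\ne0$. Thus the ray of the fake pole $-4/5$ is inessential.

Nondegeneracy enters the proof only through the following lemma.

**Lemma 4.** *Let $y\in U_I^0$, and suppose that some monomial of $F_I$ is nonzero at $y$. Then there is $\eta\in V_I$, vanishing on $J(y)$, with $dF_I(y)(\eta)\ne0$.*

*Proof.* Put $v'=\sum_{\rho\in I}v_\rho$. By (2.1) there is an arc $x(t)\in V[[t]]$, with no coordinate identically zero, such that $t^{-v'}x(t)\to y$. Let $v$ be its vector of orders and $\bar x\in V_v\cap(\mathbb C^*)^r$ its vector of leading coefficients.

Then $v\ge v'$, with strict inequality exactly on $J(y)$, and all $v_i>0$. Also $\bar x$ agrees with $y$ outside $J(y)$. By the hypothesis, $F_v$ consists of the terms of $F_I$ involving no variable from $J(y)$.

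Nondegeneracy gives $\bar\eta\in V_v$ with $dF_v(\bar x)(\bar\eta)\neq0$. Choose $\eta(t)\in V[[t]]$ with $t^{-v}\eta(t)\to\bar\eta$, and let $\eta=\lim t^{-v'}\eta(t)\in V_I$. This vector vanishes on $J(y)$ and agrees with $\bar\eta$ elsewhere. Hence $dF_I(y)(\eta)=dF_v(\bar x)(\bar\eta)\ne0$. ∎

## 3. Only essential rays contribute poles

In this section, conditions on $\operatorname{ord}f$ refer to arcs in $tV[[t]]$. Put

$$Q(T)=\sum_{m\ge0}\mu(\operatorname{ord}f>m)\,T^m,\qquad \Psi_m=\mathbb L\,\mu(\operatorname{ord}f>m)-\mu(\operatorname{ord}f\ge m).$$

Comparing coefficients gives

$$Z_f=\mathbb L^{-n}+(T-1)Q,\qquad(\mathbb L-T)Q=\mathbb L^{1-n}+\sum_{m\ge1}\Psi_mT^m.\tag{3.1}$$

For a constructible subset $U$ of a vector space and a polynomial $g$, put

$$\psi(U,g)=\mathbb L\,[U\cap g^{-1}(0)]-[U].$$

This is additive in $U$.

**Lemma 5.** *Suppose that $U$ is stable under translation by a linear subspace $K$, and that $g$ is a nonconstant affine function on every coset of $K$ in $U$. Then $\psi(U,g)=0$.*

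*Proof.* The set $U$ is an affine bundle of rank $\dim K$ over $U/K$. Each level set of $g$ is an affine bundle of rank $\dim K-1$ over $U/K$. ∎

Let $\Delta$ be a positive common multiple of the determinants of the maximal cones of $\Sigma$. A *label* consists of a nonempty $I\in\Sigma$ and a vector $\lambda\in(\Delta^{-1}\mathbb Z_{>0})^I$ whose *level* $m(\lambda)=\sum\lambda_\rho N_\rho$ is an integer. There are finitely many labels of each level. For a label, take $\beta$ as in Lemma 3 and put

$$v^\lambda=\sum_{\rho\in I}\lambda_\rho v_\rho,\qquad \kappa(\lambda)=\sum_{i\in\beta}\big(\lfloor v_i^\lambda\rfloor+1\big),$$

$$V_\lambda=\{y\in V_I:y_i=0\text{ unless }v_i^\lambda\in\mathbb Z_{>0}\},\qquad U_\lambda=U_I\cap V_\lambda\subset U_I^0 .$$

**Lemma 6.** *For $m\ge1$ we have $\Psi_m=\sum_{m(\lambda)=m}\psi(U_\lambda,F_I)\,\mathbb L^{-\kappa(\lambda)}$.*

*Proof.* Consider the lattice and reduction map

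$$\Lambda_\lambda=\{x\in V[[t]]:\operatorname{ord}x_i\ge v^\lambda_i\text{ for all }i\},\qquad \operatorname{red}x=(t^{-v^\lambda}x)|_{t=0}.$$

By (2.1), it suffices to impose the inequalities for $i\in\beta$. The linear map $\operatorname{red}$ has image $\{y\in V_I:y_i=0\text{ if }v_i^\lambda\notin\mathbb Z\}$, and its kernel has measure $\mathbb L^{-\kappa(\lambda)}$. On $\Lambda_\lambda$, the function $t^{-m(\lambda)}f$ is a polynomial over $\mathbb C[[t]]$ whose reduction modulo $t$ is $F_I\circ\operatorname{red}$.

Put $C_\lambda=\operatorname{red}^{-1}(U_\lambda)$. An arc with finite order vector $v$ lies in $C_\lambda$ exactly when all $v_i>0$ and the $\lambda_\rho$ are the nonzero coefficients of the $u_\rho$ in the expansion of $(v,m(\lambda))$ in its cone of $\Sigma$.

It follows that the $C_\lambda$ of level $m$ partition the set of arcs in $tV[[t]]$ with $\min_a\operatorname{ord}x^a\ge m$. Infinite orders cause no difficulty, since all these sets are cylinders and every nonempty cylinder contains an arc with finite order vector. These arcs contribute the stated sum to $\Psi_m$.

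It remains to show that arcs with $\min_a\operatorname{ord}x^a=m'<m$ contribute zero. Fix a label $\lambda$ of level $m'$, and let $C$ be the set of such arcs in $C_\lambda$ with $\operatorname{ord}f\ge m$. For $x\in C$ and $\eta\in\Lambda_\lambda$, Taylor's formula gives

$$f(x+t^{m-m'}\eta)\equiv f(x)+t^m\,dF_I(\operatorname{red}x)(\operatorname{red}\eta)\pmod{t^{m+1}}.$$

So $C$ is stable under translation by $t^{m-m'}\Lambda_\lambda$.

Some monomial of $F_I$ is nonzero at $\operatorname{red}x$. The vector provided by Lemma 4 lies in $V_\lambda$, and hence in the image of $\operatorname{red}$. Thus the coefficient of $t^m$ in $f$ is nonconstant and affine on each coset. Lemma 5, applied in a sufficiently high jet space, shows that $C$ contributes zero. ∎

**Lemma 7.** *If $I$ contains an inessential ray, then $\psi(U_\lambda,F_I)=0$ for every label $(I,\lambda)$.*

*Proof.* We decompose $U_\lambda$ into cells to which Lemma 5 applies.

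*Step 1: the cells.* Given $y\in U_\lambda$, take a relative interior point of the cone $I\cup J(y)$ and move it slightly in the direction $(0,-1)$. It stays in $\sigma$, and lies in the relative interior of a cone $I'\cup J'\supset I\cup J(y)$. Write

$$(0,-1)=\sum_{\rho\in I'}q_\rho u_\rho+\sum_{i\in J'}q_ie_i,\tag{3.2}$$

and put $q_i=0$ for $i\notin J'$.

A face of $I'\cup J'$ leads to this cone exactly when all the generators it omits have positive coefficients in (3.2). So $q_\rho>0$ for $\rho\in I'\setminus I$. The points of $U_\lambda$ leading to $I'\cup J'$ form the cell

$$C=\{y\in V_\lambda:\ y_i\ne0\text{ for }i\notin J',\ \ y_i=0\text{ for }i\in J'\text{ with }q_i\le0\}.$$

These cells partition $U_\lambda$. The cell $C$ is stable under translation by

$$K=\{\eta\in V_\lambda:\eta_i=0\text{ unless }q_i\ge1\}.$$

*Step 2: weights.* Give the $i$-th coordinate weight $q_i$, and write $y^{(c)}$ for the part of a vector $y$ of weight $c$. Use (2.4) with a basis adapted to $I'$. If $y_i$ occurs in the equation of $V_I$ for $y_j$, then (3.2) gives

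$$q_j-q_i=\sum_{\rho\in I'\setminus I}q_\rho(v_{\rho,i}-v_{\rho,j})\ge0 .$$

Equality holds exactly when the same term occurs in the equation of $V_{I'}$. Hence $V_{I'}$ is graded by weight. Its vectors of weight $c$ are precisely the $y^{(c)}$ with $y\in V_I$ supported in weights $\ge c$.

Every $y\in C$ is supported in weights $\ge0$, and $J(y^{(0)})=J'$. Therefore $y^{(0)}\in U^0_{I'}$.

Pairing (3.2) with $(a,-1)$ shows that a monomial $y^a$ of $F_I$ has weight

$$1-\sum_{\rho\in I'\setminus I}q_\rho d_\rho(a)\le1 .$$

Equality holds exactly for the monomials of $F_{I'}$. Consequently

$$F_I(y+\eta)=F_I(y)+dF_{I'}(y^{(0)})(\eta^{(1)})\qquad(y\in C,\ \eta\in K).\tag{3.3}$$

*Step 3: the linear term is nonzero on $K$.* Since $I'$ contains an inessential ray, $dF_{I'}(y^{(0)})$ is nonzero on $V_{I'}$. By homogeneity it involves only coordinates of weight $1$. By Step 2 there is $\eta\in V_I$, supported in weights $\ge1$, with $dF_{I'}(y^{(0)})(\eta^{(1)})\neq0$.

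We claim that $v_i^\lambda\in\mathbb Z_{>0}$ whenever $\partial_iF_{I'}(y^{(0)})\ne0$. In that case some monomial $y^a$ of $F_{I'}$ is $y_i$ times a product of variables that are nonzero at $y^{(0)}$. Since $a\cdot v^\lambda=m(\lambda)$, the number $v_i^\lambda$ is an integer. Moreover $1=q_i=-\sum_{\rho\in I'} q_\rho v_{\rho,i}$, so some $\rho$ has $q_\rho<0$ and $v_{\rho,i}>0$. This $\rho$ lies in $I$, so $v_i^\lambda>0$.

Since $V_I$ is graded by $v^\lambda$, we may project $\eta$ to $V_\lambda$. By the claim, this does not change the linear term. So (3.3) is nonconstant on each coset of $K$, and Lemma 5 gives $\psi(C,F_I)=0$. ∎

Increasing one $\lambda_\rho$ by $1$ leaves $U_\lambda$ unchanged. It increases $m(\lambda)$ by $N_\rho$ and $\kappa(\lambda)$ by $\nu_\rho$. Lemmas 6 and 7 therefore give the following formula.

**Proposition 8.** *With $I$ running over the nonempty cones all of whose rays are essential,*

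$$\sum_{m\ge1}\Psi_mT^m=\sum_I\ \frac{\displaystyle\sum_{\text{labels }\lambda\in(0,1]^I}\psi(U_\lambda,F_I)\,\mathbb L^{-\kappa(\lambda)}T^{m(\lambda)}}{\displaystyle\prod_{\rho\in I}\big(1-\mathbb L^{-\nu_\rho}T^{N_\rho}\big)} .$$

## 4. A vanishing theorem

Let $X\subset V$ be an affine open neighbourhood of $0$. From now on we replace $\mathcal Y$ by its part over $X$.

To handle nonisolated singularities we add a covector $\xi\in V^*$. On $\mathcal Y\times V^*$ put $\Phi=W-\langle\xi,x\rangle$. Let $d$ denote the differential along the fibres, which is linear in $z$ and $\xi$. Consider the Koszul complex

$$\mathcal K=\big[\ \Omega^0(-L)\xrightarrow{d\Phi\wedge}\Omega^1(-L)\longrightarrow\cdots\longrightarrow\Omega^n(-L)\ \big],$$

placed in degrees $-n,\dots,0$. It is exact outside $\mathrm{Crit}=\{d\Phi=0\}$. By (Y3), $\mathcal K^0=\mathcal O\,dx$.

Consider the proper map

$$\pi=(x,\tau,w,\xi):\ \mathcal Y\times V^*\longrightarrow S=X\times\mathbb C\times\mathbb C^{\mathcal A}\times V^*,$$

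and let $\Gamma=\pi(\mathrm{Crit}\cap B)$, a closed subset of $S$.

**Lemma 9.** *If $X$ is small enough, then $\dim\Gamma\le n$.*

*Proof.* The action of $\mathbb T$ shows that $\Gamma$ is stable under simultaneous scaling of $w$ and $\xi$. So the set of $x$ over which $\Gamma$ has a point with $\xi=0$ and $w\ne0$ is closed, being the image of a closed subset of $X\times\mathbb P(\mathbb C^{\mathcal A})$. By Lemma 4 it does not contain $0$. Shrink $X$ to avoid it.

The $w_a$ are now nilpotent modulo $\xi$ in the graded coordinate ring of $\Gamma$. By the graded Nakayama lemma, the map $\Gamma\to X\times V^*=T^*X$ is finite.

Its image is the union of the images of the finitely many varieties

$$\{(y,\xi)\in U_I\times V^*:\ d(F_I|_{V_I})=\langle\xi,dx\rangle\text{ at }y\}.$$

Here $\langle\xi,dx\rangle$ is the Liouville one-form. On each of these varieties it pulls back to the exact form $dF_I$. By generic smoothness the images are isotropic, so they have dimension at most $n$. ∎

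The next lemma is a logarithmic Akizuki–Nakano theorem of the type proved in [AMPW]. We derive the relative orbifold version from three standard properties of the Du Bois complexes $\underline\Omega^p_{Z,\Theta}$ of a variety $Z$ and a nowhere dense closed subset $\Theta$.

- **(D1)** If $g:\tilde Z\to Z$ is proper and an isomorphism over $Z\setminus\Theta$, then $\underline\Omega^p_{Z,\Theta}=Rg_*\underline\Omega^p_{\tilde Z,g^{-1}\Theta}$. See [DB, Kov].
- **(D2)** One has $\mathcal H^k(\underline\Omega^p_{Z,\Theta})=0$ for $p+k>\dim Z$. This follows from Steenbrink's vanishing theorem [St, (4.1)] for $Z$ and for $\Theta$.
- **(D3)** If $(Z,\Theta)$ is locally a finite quotient of a smooth variety with a simple normal crossing divisor, then $\underline\Omega^p_{Z,\Theta}$ is the sheaf of invariant sections of $\Omega^p(\log\Theta)(-\Theta)$ on the covers. This is the compatibility of Du Bois complexes with finite quotients [DB, §5].

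**Lemma 10.** *Let $H'=\sum h'_\rho B_\rho$ be an ample $\mathbb Q$-divisor on $\mathcal Y$. Then $H^k(\mathcal Y,\Omega^p(\lceil H'\rceil-B))=0$ for $p+k>n$.*

*Proof.* Over the coarse space of $\mathcal Y$, form the relative spectrum

$$\tilde Z=\operatorname{Spec}\bigoplus_{j\ge0}\mathcal O(\lfloor jH'\rfloor)\,t^j .$$

It has dimension $n+2$. Let $\tilde\Theta$ be the union of the zero section and the preimage of $B$. The coarse space is projective over an affine variety and $H'$ is ample. So the affinization $\tilde Z\to Z$ is proper, and it is an isomorphism over the complement of the image of the zero section.

On an orbifold chart, adjoin roots of the $z_\rho$ to clear the denominators of $H'$, and put $t'=t\prod z_\rho^{-h'_\rho}$. This presents $(\tilde Z,\tilde\Theta)$ locally as a finite quotient of a smooth variety with a normal crossing divisor, whose components are defined by $t'$ and the roots of the $z_\rho$. By (D1)–(D3), and because $Z$ is affine,

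$$H^k\big(\tilde Z,\ \Omega_{\tilde Z}^{p+2}(\log\tilde\Theta)(-\tilde\Theta)\big)=0\qquad(p+k>n),$$

where forms are taken in the orbifold sense.

Take the part of degree one in $t$. On the covers, logarithmic forms are generated by $\Omega^1_{\mathcal Y}(\log B)$ and $dt/t$. A coefficient $tg$ vanishes along $z_\rho=0$ exactly when $\operatorname{ord}_{B_\rho}g+h'_\rho>0$, that is, when $\operatorname{ord}_{B_\rho}g\ge1-\lceil h'_\rho\rceil$. By (Y4), the degree-one part therefore has the direct summand

$$t\cdot\Omega^p(\lceil H'\rceil-B)\wedge\frac{d\tau}{\tau}\wedge\frac{dt}{t}.$$

The lemma follows. ∎

Let $\alpha$ be one of the numbers $\alpha_\rho$, and let $c\in[0,\delta_*]$ be rational. Put

$$A(\alpha,c)=\sum\{B_\rho:\ \alpha_\rho=\alpha,\ \delta_\rho<c\}.$$

In particular $A(\alpha,0)=0$. Write $\mathbb H^j_\Gamma$ for hypercohomology with supports in $\pi^{-1}\Gamma$.

**Proposition 11.** *For $A=A(\alpha,c)$ we have $\mathbb H^j_\Gamma(\mathcal K(-A))=0$ for all $j\le0$.*

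*Proof.* The divisor $\sum N_\rho B_\rho=\operatorname{div}\tau$ is principal. By (Y2), the divisor

$$H'=\frac{H+\varepsilon(c-\alpha^2)\operatorname{div}\tau}{1-2\varepsilon\alpha}$$

is ample. By (2.3), its coefficients are

$$h'_\rho=\nu_\rho+\frac{\varepsilon N_\rho}{1-2\varepsilon\alpha}\Big(c-\delta_\rho-(\alpha_\rho-\alpha)^2\Big).$$

Since $\varepsilon$ is small, $\lceil H'\rceil=L+A$. This is the purpose of the quadratic term in (2.3): it makes one fan work for every $\alpha$.

Let $\mathcal F=\Omega^{n-p}(-L-A)$ be the term of $\mathcal K(-A)$ in degree $-p$. By (Y3) and (Y4),

$$\mathcal F^\vee\otimes\omega=\Omega^p(L+A-B).$$

By Lemma 10, the complex $\mathcal G=R\pi_*(\mathcal F^\vee\otimes\omega)$ has cohomology only in degrees $\le n-p$.

Apply Grothendieck duality, first to the finite quotient charts and then to the projective map from the coarse space to the smooth affine variety $S$. Since $\dim(\mathcal Y\times V^*)=2n+1$, it gives

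$$R\pi_*\mathcal F=R\mathcal Hom(\mathcal G,\omega_S)[\dim S-2n-1].$$

By Lemma 9, the local cohomology of $\omega_S$ along $\Gamma$ lies in degrees $\ge\dim S-n$. Hence the local cohomology of $R\pi_*\mathcal F$ along $\Gamma$ lies in degrees at least

$$(\dim S-n)-(n-p)-(\dim S-2n-1)=p+1 .$$

Since $\mathcal F$ sits in degree $-p$, it contributes only to total degrees $\ge1$. ∎

## 5. Essential rays give Bernstein–Sato roots

**Theorem 12.** *If $\alpha=\nu_\rho/N_\rho$ for an essential ray $\rho$, then $\tilde b_f(-\alpha)=0$.*

*Proof.* Take $X$ small enough for Lemma 9, and so that

$$P(s)f^{s+1}=b_f(s)f^s\tag{5.1}$$

for some algebraic differential operator $P(s)$ on $X$, polynomial in $s$.

The divisor of an essential ray meets $\mathrm{Crit}$, at $\xi=0$. Among all rays with $\alpha_\rho=\alpha$ whose divisor meets $\mathrm{Crit}$, let $\rho$ now denote the one with least $\delta_\rho$. Write $E=B_\rho\times V^*$.

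*Step 1: consequences of the vanishing theorem.* We claim that

$$\mathbb H^{-1}(\mathcal K/\tau\mathcal K)=0,\qquad\mathbb H^{-1}(\mathcal K|_E)=0.\tag{5.2}$$

The cohomology sheaves of both complexes are supported in $\mathrm{Crit}\cap B$, so for them $\mathbb H=\mathbb H_\Gamma$. The first equality follows from Proposition 11 with $A=0$ and the long exact sequence of multiplication by $\tau$.

For the second, put $A=A(\alpha,\delta_\rho)$. Then $A+B_\rho=A(\alpha,c)$ for $c$ slightly larger than $\delta_\rho$. Apply Proposition 11 to the first two terms of

$$0\to\mathcal K(-A-B_\rho)\to\mathcal K(-A)\to\mathcal K(-A)|_E\to0 .$$

This gives $\mathbb H^{-1}(\mathcal K(-A)|_E)=0$. By the choice of $\rho$, the divisor $A$ misses $\mathrm{Crit}$. So $\mathcal K(-A)|_E\to\mathcal K|_E$ is a quasi-isomorphism, and (5.2) follows.

We also have

$$[dx]\neq0\quad\text{in }\mathbb H^0(\mathcal K|_E).\tag{5.3}$$

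Indeed, the natural map of complexes $\mathcal K|_E\to\mathcal O_{\mathrm{Crit}\cap E}$ sends $dx$ to $1$, and $\mathrm{Crit}\cap E$ is nonempty.

*Step 2: deformation to a twisted de Rham complex.* For $k\ge1$, let $\mathcal K_k=\mathcal K\otimes\mathbb C[\hbar]/(\hbar^k)$, with differential

$$D=\hbar\,d+d\Phi\wedge .$$

This differential is linear in $z$, so $\mathcal K_k/\tau\mathcal K_k$ and $\mathcal K_k|_E$ are complexes. The graded pieces of the $\hbar$-adic filtration of $\mathcal K_k$ are copies of $\mathcal K$. Hence (5.2) also holds for every $\mathcal K_k$. The long exact sequences give two injectivity statements:

- **(i)** Multiplication by $\tau$ is injective on $\mathbb H^0(\mathcal K_k)$.
- **(ii)** Multiplication by $\hbar^k$ is an injection $\mathbb H^0(\mathcal K|_E)\to\mathbb H^0(\mathcal K_{k+1}|_E)$.

*Step 3: the functional equation.* From (5.1) we get $P(-1)\cdot1=0$ and

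$$\tilde b_f(j)\frac{f^j}{j!}=P(j)\frac{f^{j+1}}{(j+1)!}\qquad(j\ge0).$$

Multiply by $\zeta^j$ and sum over $j$. With $\theta=\zeta\partial_\zeta$, this gives

$$\tilde b_f(\theta)\,e^{\zeta f}=\zeta^{-1}P(\theta-1)\,e^{\zeta f}.$$

Define an operator $\vartheta$ on $\mathbb C[u]$ by $\vartheta u^j=u^{j+1}+ju^j$. Then $\theta\big(g(\zeta f)e^{\zeta f}\big)=(\vartheta g)(\zeta f)\,e^{\zeta f}$ for every polynomial $g$. Put $g_0=\tilde b_f(\vartheta)1$.

Choose linear coordinates on $V$, and write $P$ with all derivatives on the left. The last identity becomes

$$g_0(\zeta f)\,e^{\zeta f}=\zeta^{-1}\sum_{\mathbf j}\partial^{\mathbf j}\big(p_{\mathbf j}(x,\zeta f)\,e^{\zeta f}\big),$$

a finite sum over multi-indices, with $p_{\mathbf j}\in\mathcal O(X)[u]$.

Divide by $e^{\zeta f}$, substitute $\zeta=1/(\hbar\tau)$, and multiply by $\hbar^k$. Take $k$ large enough that all expressions below are polynomial in $\hbar$. With $\nabla_i=\hbar\partial_i+\partial_iW$, we obtain

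$$\hbar^kg_0(W/\hbar)=\tau\sum_{\mathbf j}\nabla^{\mathbf j}\,\tilde p_{\mathbf j},\qquad \tilde p_{\mathbf j}=\hbar^{k+1-|\mathbf j|}p_{\mathbf j}(x,W/\hbar)\in\mathcal O(X)[W,\hbar].$$

Over $\tau\ne0$ we have $D(g\,\iota_{\partial_i}dx)=(\nabla_ig-\xi_ig)\,dx$. So, modulo exact forms, each $\nabla_i$ may be replaced by $\xi_i$. Thus the form

$$\varphi=\Big(\hbar^kg_0(W/\hbar)-\tau\sum_{\mathbf j}\xi^{\mathbf j}\tilde p_{\mathbf j}\Big)\,dx$$

is exact over $\tau\neq0$. It is a global section of $\mathcal K_{k+1}^0$, because $W$ is regular on $\mathcal Y$.

After multiplication by a power of $\tau$, a primitive of $\varphi$ extends over $B$. So the class $[\varphi]\in\mathbb H^0(\mathcal K_{k+1})$ is killed by a power of $\tau$, and by (i) it is zero. Restricting to $E$, where $\tau=0$, gives

$$[\hbar^kg_0(W/\hbar)\,dx]=0\quad\text{in }\mathbb H^0(\mathcal K_{k+1}|_E).\tag{5.4}$$

*Step 4: the Euler relation on $E$.* Consider the $G$-invariant vector field $\mathcal E=\sum_iv_{\rho,i}\,y_i\,\partial/\partial y_i$. By (2.4), it is tangent to the fibres of $\hat Y$ over $z_\rho=0$. On those fibres

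$$\mathcal EW=N_\rho W,\qquad \mathcal Ex_i=v_{\rho,i}x_i=0,\qquad \operatorname{div}\mathcal E=\sum_{i\in\beta}v_{\rho,i}=\nu_\rho .$$

Therefore, in $\mathcal K_{k+1}|_E$,

$$D(W^j\,\iota_{\mathcal E}dx)=N_\rho\big(W^{j+1}+\hbar(j+\alpha)W^j\big)\,dx.\tag{5.5}$$

The polynomial $g_0-\tilde b_f(-\alpha)$ is a linear combination of the polynomials

$$(\vartheta+\alpha)u^j=u^{j+1}+(j+\alpha)u^j,\qquad j<\deg\tilde b_f\le k .$$

So (5.4) and (5.5) give $\tilde b_f(-\alpha)\,\hbar^k[dx]=0$ in $\mathbb H^0(\mathcal K_{k+1}|_E)$. By (ii) and (5.3), $\tilde b_f(-\alpha)=0$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

**The series $Z_f$ and $Z_{\rm top}$.** The assertion of (a) about $Z_f$ follows from (3.1), Proposition 8 and Theorem 12.

For (b), use the usual specialization [DL2]. Apply the virtual Poincaré polynomial, so that $\mathbb L=u^2$. Put $T=u^{-2s}$ and expand in $\log u$. By (a), every coefficient in the expansion of $(\mathbb L-T)Z_f$ is a rational function of $s$ with poles among the $-\nu/N$. The coefficient of $\log u$ is $2(s+1)Z_{\rm top}(s)$.

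**The equivariant series.** In §3, replace $\psi$ by

$$\psi'(U,g)=[U\cap g^{-1}(1)]-[U\cap g^{-1}(0)].$$

All the sets and subspaces used there are stable under rescaling $t$, which acts on $V_\lambda$ with weights $v^\lambda$. The affine bundles in Lemma 5 are then equivariant. So Lemmas 5–7 hold for $\psi'$ in $\mathcal M^{\hat\mu}$, with $\Psi_m$ replaced by

$$\mu(f=t^m+\cdots)-\mu(\operatorname{ord}f>m).$$

Two points remain to be checked. Both use the fact that an equivariant torsor under a $k$-dimensional torus has class $(\mathbb L-1)^k$ times that of its base, since it is built from line bundles minus their zero sections.

First, the action on $\{\operatorname{ord}f>m\}$ extends to $\mathbb C^*$. Stratifying into torsors and fixed points shows that its class equals the class with trivial action.

Second, the class of $U_\lambda\cap F_I^{-1}(1)$ must depend on $\lambda$ only modulo $\mathbb Z^I$. The cocharacters $v^\lambda$ and $v_\rho$, $\rho\in I$, generate a torus $\mathbb S$ that acts on $U_\lambda$ and scales $F_I$ by a character. Stratify $\{F_I\ne0\}$ by supports and divide $\mathbb S$ by the stabilizer, so that the action is free. Write the character as $l\chi_0$ with $l>0$ and $\chi_0$ primitive.

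Then $F_I^{-1}(1)$ is a torsor under the torus $\ker\chi_0$ over a base with a $\mu_l$-action. For any cocharacter of $\mathbb S$ of level $m>0$, the group $\mu_m$ acts on this base through the standard map $\zeta\mapsto\zeta^{m/l}$. So the class does not depend on the cocharacter. The same holds for $U_\lambda\cap F_I^{-1}(0)$ by the first point.

Hence Proposition 8 holds for $\psi'$. Its left side is now $Z_f^{\hat\mu}-Q+\mathbb L^{-n}$. Together with (3.1), this completes (a).

**The $\mathfrak p$-adic integrals.** For almost all $\mathfrak p$, the $c_a$ and the nonzero $\gamma_{ji}$ are units. The conclusion of Lemma 4, and the absence of critical points for inessential rays, are finitely many statements that a constructible set is empty. They therefore persist modulo almost all $\mathfrak p$.

For such a prime, repeat §3 with a uniformizer in place of $t$ and Haar measure in place of $\mu$. Lemma 5 becomes the statement that a nonconstant affine function is equidistributed over the residue field.

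For trivial $\chi$, this gives (3.1) and Proposition 8 with classes replaced by point counts. For nontrivial $\chi$, replace $\psi(U,g)$ by $\sum_{y\in U}\chi(g(y))$, where $\chi(0)=0$. The integral is then equal to the right side of Proposition 8 at $\mathbb L=q_{\mathfrak p}$ and $T=q_{\mathfrak p}^{-s}$. This proves (c). ∎

**Proof of Corollary 2.** Let $\mathfrak a=(f_1,\dots,f_k)$, with each $f_j$ a product of linear forms. Put $g=\sum y_jf_j$ on $V\times\mathbb C^k$. Present $g$ using the $y_j$ and a spanning set of linear forms on $V$ that contains all factors of the $f_j$.

Each initial subspace has the form $V_v\times\mathbb C^k$, and some $y_j$-derivative of each initial form is a nonzero monomial. So $g$ is nondegenerate.

Mustață [M] proved that $b_{\mathfrak a}$ is the reduced Bernstein–Sato polynomial of $g$ on $V\times\mathbb C^k$. It is therefore divisible by the local polynomial $\tilde b_g$. Integrating over $y$, as in [M], gives

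$$(\mathbb L-T)Z_g=(\mathbb L-1)\,\mathbb L^{-k}\,T\,Z_{\mathfrak a},$$

and the same identity holds $\mathfrak p$-adically. Now apply Theorem 1(b) and (c) to $g$. ∎

## References

- [AMPW] D. Arapura, K. Matsuki, D. Patel, J. Włodarczyk, *A Kawamata–Viehweg type formulation of the logarithmic Akizuki–Nakano vanishing theorem*, Math. Z. 303 (2023).
- [BMT] N. Budur, M. Mustață, Z. Teitler, *The monodromy conjecture for hyperplane arrangements*, Geom. Dedicata 153 (2011).
- [BV] B. Bories, W. Veys, *Igusa's p-adic local zeta function and the monodromy conjecture for non-degenerate surface singularities*, Mem. Amer. Math. Soc. 242 (2016).
- [CLS] D. Cox, J. Little, H. Schenck, *Toric Varieties*, Amer. Math. Soc., 2011.
- [DB] P. Du Bois, *Complexe de de Rham filtré d'une variété singulière*, Bull. Soc. Math. France 109 (1981).
- [DL1] J. Denef, F. Loeser, *Caractéristiques d'Euler–Poincaré, fonctions zêta locales et modifications analytiques*, J. Amer. Math. Soc. 5 (1992).
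- [DL2] J. Denef, F. Loeser, *Motivic Igusa zeta functions*, J. Algebraic Geom. 7 (1998).
- [DY] D. Davis, R. Yang, *Multivariate V-filtrations and the Strong Monodromy Conjecture for hyperplane arrangements*, arXiv:2605.25314.
- [E] A. Esterov, *The monodromy conjecture for high-order poles, and norms of residue antiderivatives*, arXiv:2610.22111.
- [ELT] A. Esterov, A. Lemahieu, K. Takeuchi, *On the monodromy conjecture for non-degenerate hypersurfaces*, J. Eur. Math. Soc. 24 (2022), and its corrigendum.
- [EV] H. Esnault, E. Viehweg, *Vanishing and non-vanishing theorems*, Astérisque 179–180 (1989).
- [HMY] J. Howald, M. Mustață, C. Yuen, *On Igusa zeta functions of monomial ideals*, Proc. Amer. Math. Soc. 135 (2007).
- [JKU] D. Jensen, M. Kutler, J. Usatine, *The motivic zeta functions of a matroid*, J. London Math. Soc. 103 (2021).
- [K] J. Koizumi, *Magnitude and motivic zeta functions of matroids*, arXiv:2609.07977.
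- [Kov] S. Kovács, *Steenbrink vanishing extended*, arXiv:1307.7503.
- [L1] F. Loeser, *Fonctions d'Igusa p-adiques et polynômes de Bernstein*, Amer. J. Math. 110 (1988).
- [L2] F. Loeser, *Fonctions d'Igusa p-adiques, polynômes de Bernstein, et polyèdres de Newton*, J. Reine Angew. Math. 412 (1990).
- [LPS] M. Larson, S. Payne, A. Stapledon, *The local motivic monodromy conjecture for simplicial nondegenerate singularities*, arXiv:2209.03553.
- [LV] A. Lemahieu, L. Van Proeyen, *Monodromy conjecture for nondegenerate surface singularities*, Trans. Amer. Math. Soc. 363 (2011).
- [M] M. Mustață, *Bernstein–Sato polynomials for general ideals vs. principal ideals*, arXiv:1906.03086.
- [NX] J. Nicaise, C. Xu, *Poles of maximal order of motivic zeta functions*, Duke Math. J. 165 (2016).
- [Q] M. H. Quek, *Around the motivic monodromy conjecture for non-degenerate hypersurfaces*, arXiv:2208.02566.
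- [R] *The monodromy conjecture for remarkable poles*, arXiv:2611.30999.
- [Sa] M. Saito, *On microlocal b-function*, Bull. Soc. Math. France 122 (1994).
- [St] J. Steenbrink, *Vanishing theorems on singular spaces*, Astérisque 130 (1985).
- [W] L. Wu, *The strong monodromy conjecture for hyperplane arrangements*, arXiv:2605.25335.
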